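\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\el}{\langle}
\newcommand{\er}{\rangle}
\newcommand{\lam}{\lambda}
\newcommand{\lc}{\lambda_{\mathrm c}}
\newcommand{\oo}{\infty}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\bph}{\bar\varphi}
\newcommand{\om}{\omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\pd}{\partial}
\newcommand{\per}{\mathrm{per}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Phase transition of the XY and rotor models]
{The phase transition of the XY and quantum rotor models is sharp in four or more space--time dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

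\begin{abstract}
The nearest-neighbour XY model on $\ZZ^d$ is shown to have a sharp phase transition for every $d\ge4$: correlations decay exponentially at all temperatures above the onset of long-range order. The same is proved for the quantum rotor model, at positive temperature when $d\ge4$, and in the ground state when $d\ge3$. In the last case it follows that the spectral gap stays open all the way to the superfluid transition. The main step is a lower bound, valid on any graph, for the derivative of the two-point function in terms of the two-point function itself. Together with Hardy's inequality, this improves the infrared bound by enough to make the bubble diagram converge below the critical point, even in the upper critical dimension. A second differential inequality then shows that the susceptibility is finite. The classical model in three dimensions is not covered.
\end{abstract}

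\maketitle

\section{Introduction}\label{sec-intro}

A ferromagnet is said to have a sharp phase transition if exponential decay of correlations persists up to the point at which long-range order appears. For the classical Ising model this was proved by Aizenman, Barsky and Fern\'andez \cite{ABF}, and for the quantum Ising model by Bj\"ornberg and Grimmett \cite{BG} and by Crawford and Ioffe \cite{CI}. Further proofs, and extensions to general real-valued spins, may be found in \cite{DT,EHL,PV}. These arguments work in every dimension, and none of them applies to spins with a continuous symmetry. There is a good reason for this. The XY model on $\ZZ^2$ has a whole interval of temperatures at which correlations decay as a power \cite{FS}, so that any proof of sharpness for it must make use of the dimension. The question is listed in \cite{DL} as open for every $d\ge3$. We answer it for $d\ge4$, and for the ground state of the corresponding quantum model for $d\ge3$.

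Let $L=(V,E)$ be a finite graph and let $\lam>0$. The \emph{XY model} on $L$ is the probability measure on $(\RR/2\pi\ZZ)^V$ with density proportional to
\[
\exp\Bigl\{\lam\sum_{uv\in E}\cos(\theta_u-\theta_v)\Bigr\}.
\]
The \emph{quantum rotor model} on $L$ has the Hamiltonian
\begin{equation}\label{ham}
H_L=-\lam\sum_{uv\in E}\cos(\theta_u-\theta_v)-\sum_{v\in V}\frac{\pd^2}{\pd\theta_v^2},
\end{equation}
acting on $L^2((\RR/2\pi\ZZ)^V)$. It is the $O(2)$ counterpart of the transverse-field Ising model, and is a standard model for arrays of Josephson junctions and for the transition between a Mott insulator and a superfluid \cite{FWGF}.

Each of these may be regarded as a classical model on a space--time $\XX=\ZZ^d\times\TT$. There are three cases.
\begin{itemize}
\item[(C)] The classical XY model, for which $\TT$ is a single point.
\item[(T)] The rotor model at inverse temperature $\beta<\oo$, for which $\TT=\RR/\beta\ZZ$.
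\item[(G)] The ground state of the rotor model, for which $\TT=\RR$.
\end{itemize}
For $x=(u,t)\in\XX$ we write $\|x\|=|u|+|t|$, where $|u|$ is the $\ell^1$ norm. Let $G(x)=\el\cos(\theta_0-\theta_x)\er$ be the infinite-volume two-point function with free boundary conditions. The \emph{long-range order parameter} $M$ and the \emph{critical point} $\lc$ are given by
\begin{equation}\label{defc}
M(\lam)^2:=\lim_{|u|\to\oo}G(u,0),\qquad \lc:=\inf\{\lam:M(\lam)>0\}.
\end{equation}
It is standard that $0<\lc<\oo$ when $d\ge3$; see \cite{FSS,PK}. The upper critical dimension is
\[
d_{\mathrm c}:=\begin{cases}4&\text{in cases (C) and (T)},\\ 3&\text{in case (G)}.\end{cases}
\]
Our two main results are as follows.

\begin{theorem}\label{main}
Let $d\ge d_{\mathrm c}$, in any of the cases (C), (T), (G).
\begin{itemize}
\item[(i)] If $\lam<\lc$, there exist $\alpha>0$ and $C<\oo$ such that $G(x)\le Ce^{-\alpha\|x\|}$ for all $x\in\XX$.
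\item[(ii)] If $\lam>\lc$, then $G(u,0)\ge M(\lam)^2>0$ for all $u\in\ZZ^d$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{gap}
Let $d\ge3$, and let $\lc$ be the critical point of the ground state. If $\lam<\lc$, the spectral gap of $H_L$ is bounded away from $0$, uniformly over the finite subgraphs $L$ of $\ZZ^d$. If $\lam>\lc$, the gap tends to $0$ as $L\uparrow\ZZ^d$.
\end{theorem}

The content of these theorems lies in their statements about $\lam<\lc$. No small parameter is needed, and the borderline case $d=d_{\mathrm c}$ is included. This case contains the quantum model in its physical dimension, $d=3$.

As in \cite{ABF,BG}, the proof is by differential inequalities, but the inequalities are of a different kind, since the switching lemma is not available. Its place is taken by the following bound, which holds for the XY model on an arbitrary finite graph:
\begin{equation}\label{key}
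\mathrm{cov}\bigl(\cos(\theta_0-\theta_x),\cos(\theta_y-\theta_{y'})\bigr)\ge\frac{(P-Q)^2}{2(P+Q)},
\end{equation}
where $P=G(0,y)G(y',x)$ and $Q=G(0,y')G(y,x)$. When summed over the edges $yy'$, the right side becomes a Dirichlet energy of $\sqrt G$, and Hardy's inequality may be applied if $d\ge3$. The outcome is that $G$ grows in $\lam$ at a rate proportional to the number of scales on which it nearly saturates the infrared bound. Since the infrared bound holds up to $\lc$, there can be few such scales when $\lam<\lc$.

When $d=d_{\mathrm c}$, the infrared bound allows a logarithmic divergence of the bubble diagram $\int G^2$. The above argument removes the divergence. We then prove that a finite bubble forces the susceptibility to be finite at all smaller values of $\lam$.

The models and the two differential inequalities are presented in Section \ref{sec-models}. Section \ref{sec-walk} contains the random-walk representation, and Section \ref{sec-dup} the duplication lemma from which \eqref{key} is derived. The differential inequalities are proved in Section \ref{sec-proofs}, and Theorems \ref{main} and \ref{gap} are deduced in Section \ref{sec-cons}. In Section \ref{sec-3d} we record what the method gives, and what it leaves open, for the classical model in three dimensions.

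\begin{remark}
Several ingredients are due to others. The duplicated variables of Section \ref{sec-dup} are those of Ginibre \cite{Gin}. Regev and Stephens-Davidowitz \cite{RS} applied the Cauchy--Schwarz inequality to the analogous decomposition of a Gaussian on a lattice, and a related quadratic inequality for rotors is due to Dunlop and Newman \cite{DN}. The new feature here is the choice of test vectors. Lemma \ref{compare} is a quantitative form of an observation of Messager, Miracle-Sol\'e and Pfister \cite{MMP}. The material of Section \ref{sec-walk} is essentially that of \cite{BFS,Fro,Sim}, and is proved here in a form that survives the passage to continuous time. The bubble condition was introduced for the Ising model in \cite{Aiz,AG}. For spread-out XY models above four dimensions, precise estimates on the side of finite susceptibility have been obtained in \cite{DMPS}.
\end{remark}

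\section{Classical and quantum rotor models}\label{sec-models}

\subsection{Finite XY systems}
A \emph{finite XY system} is a finite set $V$ with couplings $J_{xy}=J_{yx}\ge0$, $J_{xx}=0$, and the probability measure with density $Z^{-1}\exp\{\sum_{\{x,y\}}J_{xy}\cos(\theta_x-\theta_y)\}$ relative to normalized Haar measure $d\theta$. Write $1_x\in\ZZ^V$ for the indicator function of $x$. For $a,b\in\ZZ^V$, let
\[
f(a):=\el e^{ia\cdot\theta}\er=\el\cos(a\cdot\theta)\er,\qquad G(x,y):=f(1_x-1_y),
\]
and
\[
R(a,b):=\mathrm{cov}\bigl(\cos(a\cdot\theta),\cos(b\cdot\theta)\bigr)=\tfrac12f(a+b)+\tfrac12f(a-b)-f(a)f(b).
\]
The Ginibre inequalities \cite{Gin} state that $f(a)\ge0$ and $R(a,b)\ge0$. Since $\pd f(a)/\pd J_{xy}=R(a,1_x-1_y)$, each $f(a)$ is non-decreasing in the couplings.

\subsection{The space--time model}\label{ssec-st}
We equip $\TT$ with Lebesgue measure (or a unit mass, in case (C)), and $\XX$ with the product $dx$ of this and counting measure. Let $I=\TT$ in cases (C) and (T), and let $I$ be a bounded interval in case (G). To each vertex $v$ of a finite graph $L$ attach an independent process $(\theta_{(v,t)}:t\in I)$. This is a uniform angle in case (C), a Brownian loop on the circle in case (T), and a stationary Brownian motion on the circle in case (G), with generator $d^2/d\theta^2$. The \emph{space--time model} on $L\times I$ is obtained by weighting their joint law by
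\[
\exp\Bigl\{\lam\sum_{uv\in E}\int_I\cos(\theta_{(u,t)}-\theta_{(v,t)})\,dt\Bigr\}.
\]
By the Feynman--Kac formula (see \cite{KP}, for example), this represents the Gibbs state of $H_L$ in case (T). In case (G), we write $\el\cdot\er_L$ for the limit as $I\uparrow\RR$. If $\Omega>0$ is the normalized ground state of $H_L$, and $E_L$ its energy, then
\begin{equation}\label{FK}
\bigl\el \overline{A(\theta_{(\cdot,0)})}\,A(\theta_{(\cdot,t)})\bigr\er_L=\bigl(A\Omega,\,e^{-|t|(H_L-E_L)}A\Omega\bigr).
\end{equation}

In cases (T) and (G), the space--time model is a limit of finite XY systems. Replace $I$ by a grid of mesh $\eps$, and use the coupling $\lam\eps$ between spatial neighbours and $1/(2\eps)$ between consecutive times. When $\lam=0$, the resulting random walks on the circle converge weakly to the above Brownian processes as $\eps\to0$. It follows that the $f(a)$ converge for every $\lam$, uniformly in the positions of the points that support $a$. We call this the \emph{discretized model}.

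By the Ginibre inequalities, the $f(a)$ increase to limits as $L\times I\uparrow\XX$, and the limits are invariant under the symmetries of $\XX$. Any inequality between finitely many of the $f(a)$ that holds for all finite XY systems therefore holds on $\XX$ also. We keep the notation $f$, $G$, $R$ for the limits, so that $G(x,y)=G(y-x)$.

Unless stated otherwise, the letters $c$ and $C$ denote positive constants that may depend on $d$, $\beta$, and a compact interval $[\lam_0,\lam_1]\subset(0,\oo)$ containing $\lam$. The unit vectors of $\ZZ^d$ are written $e_i$, and are viewed as points of $\XX$ with time coordinate $0$.

\begin{lemma}\label{basic}
(a) For $\ell<\oo$, there exists $c_\ell>0$ such that
\begin{equation}\label{harnack}
G(x+y)\ge c_\ell\,G(x)>0,\qquad x\in\XX,\ \|y\|\le\ell.
\end{equation}
(b) We have $G(u,t)\le G(v,t)$ whenever $d|v|\le|u|$. Furthermore, $G(u,t)\le C\,G(u,0)$.
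\end{lemma}

\begin{proof}
(a) In a finite XY system, condition on $\theta_y=0$. Then
\[
G(x,z)=\el\cos\theta_x\cos\theta_z\er+\el\sin\theta_x\sin\theta_z\er.
\]
The first term is at least $G(x,y)G(y,z)$ by the Ginibre inequality. The second is non-negative, as one sees by expanding the weight in powers of sines and cosines. Thus $G(x+y)\ge G(x)G(y)$ on $\XX$. By comparison with a graph having one or two vertices, $G(0,t)\ge c$ for $|t|\le1$, and $G(e_i)\ge c$.

(b) The inequality of Messager and Miracle-Sol\'e \cite{MM} (see also \cite{EL} for the XY model) concerns a system invariant under a reflection $\Theta$, in which any bond crossing the mirror joins a point to its image. It states that $G(x,y)\ge G(x,\Theta y)$ for $x$, $y$ on the same side of the mirror. Coordinate and diagonal reflections of $\ZZ^d$ give
\[
G(u,t)\le G(\max_i|u_i|\,e_1,t)\le G(|v|e_1,t)\le G(v,t).
\]
In case (G), reflection in time gives $G(u,t)\le G(u,0)$. In case (T), use \eqref{harnack}.
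\end{proof}

In particular, the limit in \eqref{defc} exists and equals $\inf_uG(u,0)$. This proves Theorem \ref{main}(ii).

\subsection{The differential inequalities}
The \emph{susceptibility} and the \emph{bubble diagram} are
\[
\chi(\lam):=\int_\XX G(x)\,dx,\qquad B(\lam):=\int_\XX G(x)^2\,dx.
\]
For $r\ge1$ and $u\in\ZZ^d$, let
\[
\Ga(u):=\int_\TT G(u,t)\,dt,\qquad w_r(u):=e^{-|u|/r},\qquad X_r(\lam):=\sum_uw_r(u)\Ga(u).
\]
The quantity $X_r$ is the susceptibility at spatial scale $r$. Our principal inequality is the following.

\begin{theorem}\label{pdi1}
Let $d\ge3$. There exists $c_d>0$, depending on $d$ only, such that, for $r\ge1$ and almost every $\lam$ in any interval on which $X_r$ is finite,
\begin{equation}\label{eq-pdi1}
\frac{\pd}{\pd\lam}\log X_r\ge c_d\sum_u\frac{w_r(u)\Ga(u)}{1+|u|^2}-2d\,\frac{X_r}{r^2}.
\end{equation}
\end{theorem}

The second inequality is stated in its integrated form, and holds in every dimension.

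\begin{theorem}\label{pdi2}
Let $0<\lam_0<\lam_1<\oo$, and suppose that $\sup_{\lam<\lam_1}B(\lam)<\oo$. There exists $C<\oo$ such that
\[
\chi(\lam)\le\frac{C}{\lam_1-\lam},\qquad\lam_0\le\lam<\lam_1.
\]
\end{theorem}

\section{The random-walk representation}\label{sec-walk}

\subsection{Walks and their weights}
Consider a finite XY system. We allow the spins to have variable lengths: for $\rho\in[0,1]^V$, let $\ph_x=\sqrt{\rho_x}\,e^{i\theta_x}$. For a polynomial $F$ in the $\ph_x$ and $\bph_x$, let
\[
[F]_\rho:=\int F\exp\Bigl\{\sum_{\{x,y\}}J_{xy}\,\mathrm{Re}(\ph_x\bph_y)\Bigr\}\,d\theta,
\]
and let $Z(\rho):=[1]_\rho$ and $\el F\er_\rho:=[F]_\rho/Z(\rho)$. We set $[F]_\rho=0$ if $\rho$ has a negative coordinate, and we omit the subscript when $\rho\equiv1$. By the Ginibre inequalities, for any monomial $F$,
\begin{equation}\label{mono}
0\le\el F\er_\rho\le\el F\er\le1.
\end{equation}

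A \emph{walk} $\om:x\to y$ is a sequence $x=x_0,x_1,\dots,x_n=y$ of vertices, $n\ge0$, together with holding times $t_0,\dots,t_n>0$. Its local time is $L_\om=\sum_kt_k1_{x_k}$. Let $\mu$ be the measure on walks given by $\prod_{k=1}^n\frac12J_{x_{k-1}x_k}\prod_{k=0}^ndt_k$, and define the \emph{weight}
\[
\Psi_\rho(\om):=\frac{Z(\rho-L_\om)}{Z(\rho)}.
\]
We write $\bar\pd_y$ for $\pd/\pd\bph_y$.

\begin{lemma}[\cite{BFS}]\label{rw}
For any polynomial $F$,
\begin{equation}\label{eq-rw}
\el\ph_xF\er_\rho=\sum_y\int_{\om:x\to y}\Psi_\rho(\om)\,\el\bar\pd_yF\er_{\rho-L_\om}\,d\mu(\om).
\end{equation}
In particular, $\el\ph_x\bph_y\er_\rho$ is the total weight $\int_{\om:x\to y}\Psi_\rho\,d\mu$.
\end{lemma}

\begin{proof}
The mean of $\ph_x\cdot\ph_x^j\bph_x^k$ over $\theta_x$ vanishes unless $k=j+1$, in which case it equals $\rho_x^k=\int_0^{\rho_x}k(\rho_x-t)^{k-1}dt$. Applying this to the power series of the integrand of $[F]_\rho$, we obtain
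\[
[\ph_xF]_\rho=\int_0^\oo\Bigl[\bar\pd_xF+\tfrac12\sum_yJ_{xy}\ph_yF\Bigr]_{\rho-t1_x}\,dt.
\]
Now iterate. The holding times sum to at most $|V|$, so the remainder after $n$ steps is $O(K^n/n!)$ for some $K$.
\end{proof}

\begin{lemma}\label{super}
If $\om$ and $\om'$ have no vertex in common, and $L_\om\le1$, then $\Psi_{1-L_\om}(\om')\ge\Psi(\om')$.
\end{lemma}

\begin{proof}
We may assume $L_{\om'}\le1$. As $s$ increases from $0$ to $1$, the couplings $J_{xy}\sqrt{\rho_x\rho_y}$ decrease, both for $\rho=1-sL_{\om'}$ and for $\rho=1-L_\om-sL_{\om'}$. Since the supports are disjoint, each coupling decreases no faster in the second system than in the first. The mean of $\cos(\theta_x-\theta_y)$ is also no greater in the second system. Hence $\log Z$ decreases no faster there.
\end{proof}

\subsection{Applications of the representation}
By \eqref{mono} and \eqref{eq-rw}, any monomial $F$ satisfies the \emph{Gaussian inequality}
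\begin{equation}\label{gauss}
\el\ph_xF\er\le\sum_yG(x,y)\,\el\bar\pd_yF\er.
\end{equation}
The next lemma is a variant of this.

\begin{lemma}\label{split}
For $a,b\in\ZZ^V$,
\[
f(a+b)\le f(a)f(b)+K\max\{G(x,y):a_x\ne0,\ b_y\ne0\},
\]
where $K$ depends only on the $\ell^1$ norms of $a$ and $b$.
\end{lemma}

\begin{proof}
Since $f$ is even, we may assume that $\sum_xa_x\ge0$. Write $e^{ia\cdot\theta}=\ph_{x_1}\cdots\ph_{x_k}F_1$, where $F_1$ is a monomial of degree at most $k$ in the $\bph_x$, and write $e^{ib\cdot\theta}$ as a monomial $F_2$. Apply \eqref{eq-rw} to each $\ph_{x_j}$ in turn. By \eqref{mono}, the terms in which all $k$ derivatives fall on $F_1$ contribute at most $f(a)f(b)$. In any other term, some walk ends in the support of $b$. On integrating the walks in reverse order and using \eqref{mono}, we bound such a term by a product of $k$ two-point functions, one of which joins the two supports.
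\end{proof}

For $S\subseteq V$, let $\pi_S(x,y)$ be the integral of $\Psi$ over the walks $x\to y$ that visit $S$. Suppose $x\notin S$, and for $z\in S$ let
\[
h(z):=\sum_{z'\notin S}\tfrac12J_{z'z}\int_{\om:x\to z'}\Psi(\om)\,1\{\om\text{ avoids }S\}\,d\mu(\om).
\]
Split a walk at its first visit to $S$, and integrate over its second part. If the first part is $\om$ and the visit is at $z$, the second part contributes $\el\ph_z\bph_y\er_{1-L_\om}$. This is at most $G(z,y)$, and it equals $1$ when $y=z$. Therefore,
\begin{equation}\label{entrance}
\pi_S(x,y)\le\sum_{z\in S}h(z)G(z,y),\qquad h(z)\le\min\Bigl\{G(x,z),\ \sum_{z'\notin S}\tfrac12J_{z'z}G(x,z')\Bigr\}.
\end{equation}

We return to the space--time model on $\XX$, and introduce the abbreviations
\begin{gather*}
R_x(b):=R(1_0-1_x,\,b),\qquad R_x(y,y'):=R_x(1_y-1_{y'}),\\
P:=G(0,y)G(y',x),\qquad Q:=G(0,y')G(y,x).
\end{gather*}

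\begin{lemma}[Simon and tree inequalities]\label{tree}
(a) Let $A_n=\{z\in\XX:n\le\|z\|\le n+3\}$. For $\|x\|>n+3$,
\[
G(x)\le C\int_{A_n}G(z)G(x-z)\,dz.
\]
(b) For $x,y,y'\in\XX$,
\[
R_x(y,y')\ge\tfrac12(P+Q)-C\int_\XX G(0,z)G(x,z)G(y,z)G(y',z)\,dz.
\]
\end{lemma}

\begin{proof}
Partition each time-line into \emph{cells}, being intervals of a fixed length not exceeding $1$. In case (C), a cell is a single vertex. We work first with the discretized model in a finite volume.

Let $S$ be a cell, and let $S^+$ be the union of $S$ with its spatial neighbours. We use the first bound on $h(z)$ in \eqref{entrance} for the two end-vertices of $S$, and the second bound for the other vertices. These others are joined to the complement of $S$ by spatial bonds only, whose couplings sum to at most $2d\lam$. Thus, uniformly in $\eps$,
\begin{equation}\label{cell}
\pi_S(x,y)\le(2+d\lam)\max_{z\in S^+}G(x,z)\,\max_{z\in S}G(z,y).
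\end{equation}
This holds also when $x\in S$, since $\pi_S(x,y)=G(x,y)$ and $G(x,x)=1$.

Every walk from $0$ to $x$ visits a cell contained in $A_n$, so that $G(0,x)\le\sum_{S\subseteq A_n}\pi_S(0,x)$. For (b), we have by \eqref{eq-rw} that
\begin{align*}
\el\ph_0\bph_x\ph_y\bph_{y'}\er={}&\int_{\om:0\to x}\Psi(\om)\el\ph_y\bph_{y'}\er_{1-L_\om}\,d\mu\\
&+\int_{\om:0\to y'}\Psi(\om)\el\ph_y\bph_x\er_{1-L_\om}\,d\mu.
\end{align*}
Expand the inner correlations as integrals over walks $\om'$, retain only those $\om'$ that are disjoint from $\om$, and apply Lemma \ref{super}. Two walks that meet must visit a common cell, whence
\begin{align*}
\el\ph_0\bph_x\ph_y\bph_{y'}\er\ge{}&G(0,x)G(y,y')+Q\\
&-\sum_S\bigl[\pi_S(0,x)\pi_S(y,y')+\pi_S(0,y')\pi_S(y,x)\bigr].
\end{align*}
Average this with the inequality in which $y$ and $y'$ are interchanged, to obtain a lower bound for $R_x(y,y')$.

In both (a) and (b), we now insert \eqref{cell} and let $\eps\to0$. The two-point functions inside the sums over cells are bounded above by their infinite-volume limits. By \eqref{harnack}, the maxima may then be replaced by integrals over the cells, at the cost of a constant. Finally, let the volume increase to $\XX$.
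\end{proof}

\section{The duplication lemma}\label{sec-dup}

The proof of the Ginibre inequality writes a covariance as a sum of squares. We shall regard this sum as the squared norm of a vector, and bound it below by testing against other vectors. In this section we work with a finite XY system.

\subsection{Correlations as inner products}

\begin{theorem}[Duplication lemma]\label{dup}
There exist vectors $\xi(a)$, $a\in\ZZ^V$, in a real Hilbert space such that
\begin{equation}\label{gram}
\bigl(\xi(a),\xi(b)\bigr)=f\Bigl(\frac{a+b}2\Bigr)f\Bigl(\frac{a-b}2\Bigr)\qquad\text{whenever }a-b\in2\ZZ^V.
\end{equation}
In particular, $\|\xi(a)\|^2=f(a)$, and the vector
\[
\eta(a,b):=\xi(a+b)-\xi(a-b)
\]
satisfies $\|\eta(a,b)\|^2=2R(a,b)$.
\end{theorem}

\begin{proof}
Write the right side of \eqref{gram} as an integral over two configurations $\theta$, $\theta'$, and substitute $\theta=\sigma+\tau$, $\theta'=\sigma-\tau$. The map $(\sigma,\tau)\mapsto(\theta,\theta')$ is a surjective homomorphism of tori, and so it preserves Haar measure. With $\sigma_e=\sigma_x-\sigma_y$ for $e=\{x,y\}$, the integral becomes
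\[
\frac1{Z^2}\iint e^{ia\cdot\sigma}e^{ib\cdot\tau}\exp\Bigl\{2\sum_eJ_e\cos\sigma_e\cos\tau_e\Bigr\}\,d\sigma\,d\tau.
\]
On expanding the exponential, this equals $\sum_n\xi_n(a)\xi_n(b)$, where $n=(n_e)$ ranges over families of non-negative integers, and
\[
\xi_n(a):=\frac1Z\prod_e\Bigl(\frac{(2J_e)^{n_e}}{n_e!}\Bigr)^{1/2}\int e^{ia\cdot\sigma}\prod_e(\cos\sigma_e)^{n_e}\,d\sigma\in\RR.
\]
Finally, $\|\eta(a,b)\|^2=f(a+b)+f(a-b)-2f(a)f(b)$ by \eqref{gram}.
\end{proof}

\subsection{Applications of duplication}
Here is the inequality \eqref{key}. The notation is that introduced before Lemma \ref{tree}, with $0$ an arbitrary vertex.

\begin{lemma}\label{wronsk}
For any vertices $x$, $y$, $y'$ such that $P+Q>0$,
\[
2R_x(y,y')\ge\frac{(P-Q)^2}{P+Q}.
\]
\end{lemma}

\begin{proof}
Let $a=1_0-1_x$ and $b=1_y-1_{y'}$, and take as test vector $\xi(k)$ with
\[
k=1_0+1_x-1_y-1_{y'}.
\]
Then
\begin{alignat*}{2}
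\tfrac12(a+b+k)&=1_0-1_{y'},&\qquad\tfrac12(a+b-k)&=1_y-1_x,\\
\tfrac12(a-b+k)&=1_0-1_y,&\tfrac12(a-b-k)&=1_{y'}-1_x,
\end{alignat*}
so that $(\eta(a,b),\xi(k))=Q-P$ by \eqref{gram}. By \eqref{gauss},
\[
\|\xi(k)\|^2=\el\ph_0\ph_x\bph_y\bph_{y'}\er\le P+Q.
\]
The claim follows by the Cauchy--Schwarz inequality.
\end{proof}

A second choice of test vector allows us to compare the responses of different observables to the same perturbation.

\begin{lemma}\label{ratio}
For $a,p,q\in\ZZ^V$,
\[
\bigl|R(a,p)f(q)-R(a,q)f(p)\bigr|\le\sqrt{R(a,p+q)\,R(a,p-q)}.
\]
\end{lemma}

\begin{proof}
By \eqref{gram},
\begin{align*}
\bigl(\eta(a,p+q),\eta(a,p-q)\bigr)
&=[f(a+p)+f(a-p)]f(q)-[f(a+q)+f(a-q)]f(p)\\
&=2R(a,p)f(q)-2R(a,q)f(p).
\end{align*}
Now apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{compare}
Let $f$ and $f'$ correspond to couplings $J\le J'$, and suppose $f(q)>0$. Then
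\[
\Bigl|\frac{f'(p)}{f'(q)}-\frac{f(p)}{f(q)}\Bigr|\le\frac{\sqrt{f'(p-q)-f(p-q)}}{f(q)^2}.
\]
\end{lemma}

\begin{proof}
Let $f_s$ correspond to $J+s(J'-J)$, and denote $d/ds$ by a dot. We have $\dot f_s(b)=\sum_{\{x,y\}}(J'_{xy}-J_{xy})R(1_x-1_y,b)$. By Lemma \ref{ratio} and the Cauchy--Schwarz inequality,
\[
\Bigl|\frac d{ds}\frac{f_s(p)}{f_s(q)}\Bigr|\le\frac{\bigl(\dot f_s(p+q)\,\dot f_s(p-q)\bigr)^{1/2}}{f(q)^2}.
\]
Integrate over $s\in[0,1]$, apply the Cauchy--Schwarz inequality once more, and note that $f'(p+q)-f(p+q)\le1$.
\end{proof}

The three lemmas above, together with \eqref{gauss} and Lemma \ref{split}, hold also for the space--time model, by the remarks in Section \ref{ssec-st}.

\section{Proofs of Theorems \ref{pdi1} and \ref{pdi2}}\label{sec-proofs}

In a finite volume, $\pd G(0,x)/\pd\lam$ is the integral of the non-negative quantity $R_x(y,y')$ over the spatial bonds $yy'$. By Fatou's lemma, in infinite volume,
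\[
G_{\lam''}(x)-G_{\lam'}(x)\ge\int_{\lam'}^{\lam''}d\lam\,\sum_{i=1}^d\int_\XX R_x(y,y+e_i)\,dy,\qquad\lam'<\lam''.
\]
Hence, if $W\ge0$ and $\int WG\,dx$ is finite on an interval of values of $\lam$, then almost everywhere on that interval
\begin{equation}\label{deriv}
\frac\pd{\pd\lam}\int WG\,dx\ge\sum_{i=1}^d\iint W(x)R_x(y,y+e_i)\,dx\,dy.
\end{equation}
All the functions of $\lam$ that we differentiate are non-decreasing. The increment of such a function is at least the integral of its derivative, so our differential inequalities may be integrated.

\begin{proof}[Proof of Theorem \ref{pdi1}]
We omit the subscript $r$. Let
\[
F(u):=\sum_{u'}w(u')\Ga(u'-u)=\sum_{u'}w(u+u')\Ga(u').
\]
By the triangle inequality, for neighbours $u$, $v$,
\begin{equation}\label{Fbounds}
F(u)\ge w(u)X,\qquad e^{-1/r}\le\frac{F(v)}{F(u)}\le e^{1/r}.
\end{equation}

Apply \eqref{deriv} with $W(u,t)=w(u)$, and insert Lemma \ref{wronsk}. Fix an edge $uv$ of $\ZZ^d$, and let $y=(u,t)$ and $y'=(v,t)$. The integrals of $P$ and $Q$ against $W(x)\,dx\,dt$ are
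\[
\bar P=\Ga(u)F(v),\qquad\bar Q=\Ga(v)F(u).
\]
By the Cauchy--Schwarz inequality, the corresponding integral of $(P-Q)^2/(P+Q)$ is at least
\[
\frac{(\bar P-\bar Q)^2}{\bar P+\bar Q}\ge\bigl(\bar P^{1/2}-\bar Q^{1/2}\bigr)^2.
\]
Therefore,
\begin{equation}\label{dirichlet}
\frac{\pd X}{\pd\lam}\ge\frac12\sum_{uv}\Bigl(\sqrt{\Ga(u)F(v)}-\sqrt{\Ga(v)F(u)}\Bigr)^2.
\end{equation}

Let $\zeta=\sqrt{w\Ga}$, so that $\sum_u\zeta(u)^2=X$. By the first part of \eqref{Fbounds}, the summand in \eqref{dirichlet} is at least
\[
X\Bigl(\zeta(u)\sqrt{F(v)/F(u)}-\zeta(v)\sqrt{w(u)/w(v)}\Bigr)^2.
\]
Each of the two square roots differs from $1$ by at most $1/r$. Since $(s+s')^2\ge\frac12s^2-s'^2$ for real $s$ and $s'$, the last display is at least
\[
X\Bigl(\tfrac12\bigl(\zeta(u)-\zeta(v)\bigr)^2-\frac2{r^2}\bigl(\zeta(u)^2+\zeta(v)^2\bigr)\Bigr).
\]
On summing over the edges,
\[
\frac\pd{\pd\lam}\log X\ge\frac14\sum_{uv}\bigl(\zeta(u)-\zeta(v)\bigr)^2-2d\,\frac X{r^2}.
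\]
Hardy's inequality on $\ZZ^d$ (see \cite{KPP,RoS}) states that, for $d\ge3$, there exists $c_d>0$ such that
\[
\sum_{uv}\bigl(\zeta(u)-\zeta(v)\bigr)^2\ge4c_d\sum_u\frac{\zeta(u)^2}{1+|u|^2},\qquad\zeta\in\ell^2(\ZZ^d).
\]
Inequality \eqref{eq-pdi1} follows.
\end{proof}

The second proof has two steps. The tree inequality shows that a bond joining two distant points would have a large effect on $G$. Lemma \ref{ratio} then transfers this effect to the bonds that are actually present.

\begin{proof}[Proof of Theorem \ref{pdi2}]
Let $\lam\in[\lam_0,\lam_1)$, and let $W(x)=e^{-\|x\|/r}$. Writing $*$ for convolution on $\XX$, we set
\[
Y:=\int W\,G\,dx,\qquad N:=\int W\,(G*G)\,dx.
\]
Both are finite, since $G\le1$ and $G*G\le B$. Since $W(x+y)\ge W(x)W(y)$, we have $N\ge Y^2$.

Let $\ell\ge1$ be an integer, and put $y'=y+\ell e_1$ in Lemma \ref{tree}(b). Then
\[
\int P\,dy=G*G(x-\ell e_1),\qquad\int Q\,dy=G*G(x+\ell e_1),
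\]
while the tree term integrates over $y$ to $C\,[G*G(\ell e_1)]\,[G*G(x)]$. Hence
\[
\iint W(x)R_x(y,y+\ell e_1)\,dx\,dy\ge\bigl(e^{-\ell/r}-C\,G*G(\ell e_1)\bigr)N.
\]
By hypothesis and monotone convergence, $\bar G:=\sup_{\lam<\lam_1}G_\lam$ is square-integrable, so that $\bar G*\bar G(\ell e_1)\to0$ as $\ell\to\oo$. We fix $\ell$ such that $C\,\bar G*\bar G(\ell e_1)\le\frac14$. For $r\ge4\ell$,
\begin{equation}\label{longbond}
\iint W(x)R_x(y,y+\ell e_1)\,dx\,dy\ge\tfrac12N.
\end{equation}
From here on, constants may depend on $\ell$, but not on $r$ or $\lam$.

Let $y_k=y+ke_1$. For $0\le k<\ell$, we shall apply Lemma \ref{ratio} with
\[
a=1_0-1_x,\qquad p=1_{y_{k+1}}-1_y,\qquad q=1_{y_k}-1_y.
\]
We need an upper bound for $R_x(p+q)$. By two applications of \eqref{gauss}, the second after complex conjugation,
\begin{align*}
f(a+p+q)&\le G(0,x)f(p+q)+2G(0,y)\bigl[G(x,y_k)+G(x,y_{k+1})\bigr],\\
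f(a-p-q)&\le G(0,x)f(p+q)+2G(x,y)\bigl[G(0,y_k)+G(0,y_{k+1})\bigr].
\end{align*}
By \eqref{harnack}, therefore, $R_x(p+q)\le C\,G(y)G(x-y)$. Since $f(p),f(q)\ge c$, Lemma \ref{ratio} yields
\[
\Bigl|\frac{R_x(y,y_{k+1})}{G(y,y_{k+1})}-\frac{R_x(y,y_k)}{G(y,y_k)}\Bigr|\le C\sqrt{G(y)G(x-y)\,R_x(y_k,y_{k+1})}.
\]
We sum over $k$, noting that $R_x(y,y_0)=0$ and $G\le1$, and find that
\[
R_x(y,y_\ell)\le C\sum_{k=0}^{\ell-1}\sqrt{G(y)G(x-y)\,R_x(y_k,y_{k+1})}.
\]

Integrate this against $W(x)\,dx\,dy$. By \eqref{longbond}, the Cauchy--Schwarz inequality, and a shift of the variable $y$,
\[
\tfrac12N\le C\ell\,N^{1/2}\Bigl(\iint W(x)R_x(y,y+e_1)\,dx\,dy\Bigr)^{1/2}.
\]
In combination with \eqref{deriv}, this gives
\begin{equation}\label{riccati}
\frac{\pd Y}{\pd\lam}\ge cN\ge cY^2
\end{equation}
for almost every $\lam\in[\lam_0,\lam_1)$. Thus the negative function $-1/Y$ increases at rate at least $c$, whence $1/Y(\lam)\ge c(\lam_1-\lam)$. Finally, $Y\uparrow\chi$ as $r\to\oo$.
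\end{proof}

\section{Consequences of the inequalities}\label{sec-cons}

Throughout this section, $d\ge3$. We begin with the infrared bound. This is a statement about periodic boundary conditions, whereas $\lc$ is defined through the free state, and Lemma \ref{compare} is used to pass between the two.

\begin{lemma}[Infrared bound]\label{IR}
There exists $C_d$, depending on $d$ only, such that
\[
X_r(\lam)\le\frac{C_d\,r^2}\lam,\qquad r\ge1,\ 0<\lam<\lc.
\]
\end{lemma}

\begin{proof}
Let $L_n$ be the box $[-n,n)^d$, and let $L_n^\per$ be the torus obtained by adding the wrap-around edges. Let $G_n$ and $G_n^\per$ be their two-point functions, with $I\uparrow\RR$ in case (G). By the Ginibre inequality, $G_n\le G_n^\per$.

Consider the logarithm of the partition function per unit of space--time volume; in case (G) this is $-E_L/|V|$. It is convex in $\lam$, and its derivative is the sum of $\el\cos(\theta_u-\theta_v)\er_L$ over the edges, divided by $|V|$. It has the same limit along $L_n$ and $L_n^\per$, since these graphs differ by $o(n^d)$ edges. By the monotonicity of $X_r$, it suffices to consider $\lam<\lc$ at which this limit is differentiable. At such $\lam$, the derivatives along the two sequences have the same limit, which is to say that $G_n^\per(e_i)\to G(e_i)$.

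Apply Lemma \ref{compare} to $L_n$ and $L_n^\per$, with $p=1_{(v,0)}-1_0$ and $q=1_{(u,0)}-1_0$, for neighbours $u$, $v$. This shows that $G_n^\per(v,0)/G_n^\per(u,0)\to G(v,0)/G(u,0)$. By induction on $|u|$,
\begin{equation}\label{perfree}
G_n^\per(u,0)\to G(u,0),\qquad u\in\ZZ^d.
\end{equation}

Let $I=\TT$ in cases (C) and (T), and let $I$ now be any bounded interval in case (G). On the torus, define
\[
\Phi_u:=|I|^{-1/2}\int_Ie^{i\theta_{(u,t)}}\,dt,\qquad K_n(u):=\el\Phi_0\bar\Phi_u\er.
\]
The theorem of Fr\"ohlich, Simon and Spencer \cite{FSS} applies to vector-valued spins on an even torus, with nearest-neighbour coupling $\lam$ and an arbitrary single-spin distribution of compact support. It bounds the Fourier transform of the two-point function of each component by $1/(2\lam\mathcal E(k))$, where $k\ne0$ and $\mathcal E(k)=\sum_i(1-\cos k_i)$. We take a spin to be a whole time-line of the discretized model, scaled by $\sqrt\eps$, and deduce that
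\[
0\le\hat K_n(k)\le\frac1{\lam\mathcal E(k)},\qquad k\ne0.
\]
Along a subsequence, therefore, $K_n(u)\to K(u)=\int e^{ik\cdot u}\,\nu(dk)$, where $\nu$ is a finite positive measure on $[-\pi,\pi)^d$ whose density away from $0$ is at most $(2\pi)^{-d}/(\lam\mathcal E(k))$.

There is no atom at $0$. Indeed, as the cube $D$ increases to $\ZZ^d$,
\[
\nu(\{0\})=\lim_D\frac1{|D|^2}\sum_{u,v\in D}K(u-v)\le|I|\lim_D\frac1{|D|^2}\sum_{u,v\in D}G(u-v,0),
\]
by the Cauchy--Schwarz inequality in the time variable, stationarity in time, and \eqref{perfree}. The right side is $|I|M(\lam)^2=0$.

The Fourier transform $\hat w_r$ is a product of Poisson kernels. It is non-negative, has mean $1$, and is at most $Cr^d$. On treating $|k|\le1/r$ and $|k|>1/r$ separately,
\[
\sum_uw_r(u)K(u)=\int\hat w_r\,d\nu\le\frac1\lam\int\frac{\hat w_r(k)}{\mathcal E(k)}\,\frac{dk}{(2\pi)^d}\le\frac{C_d\,r^2}\lam.
\]
Finally, $K(u)\ge|I|^{-1}\int_I\int_IG(u,t-s)\,ds\,dt$. The right side equals $\Ga(u)$ in cases (C) and (T), and increases to $\Ga(u)$ as $I\uparrow\RR$ in case (G).
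\end{proof}

Let
\[
z_n(\lam):=4^{-n}X_{2^n}(\lam),\qquad n\ge0.
\]
Lemma \ref{IR} says that this sequence is bounded. Theorem \ref{pdi1} improves on this as follows.

\begin{theorem}\label{improved}
If $d\ge3$ and $\lam<\lc$, then $\sum_nz_n(\lam)^{1+s}<\oo$ for every $s>0$.
\end{theorem}

\begin{proof}
Fix $\lam_1\in(\lam,\lc)$, and let $S_r$ denote the sum in \eqref{eq-pdi1}, which is non-decreasing in $\lam$. We integrate \eqref{eq-pdi1} over $[\lam,\lam_1]$, and use Lemma \ref{IR} both for its last term and at the endpoint $\lam_1$, to obtain
\begin{equation}\label{selfimp}
\frac{X_r(\lam)}{r^2}\le C\exp\bigl\{-c_d(\lam_1-\lam)S_r(\lam)\bigr\}.
\end{equation}
For $k<n$, we have $w_{2^k}=(w_{2^{k+1}})^2\le w_{2^{k+1}}w_{2^n}$. Also,
\[
\sum_{k\ge0}4^{-k}w_{2^{k+1}}(u)\le\frac C{1+|u|^2}.
\]
Therefore $\sum_{k<n}z_k\le CS_{2^n}$. Let $\Sigma_n=z_0+\dots+z_n$, with $\Sigma_{-1}=0$. Since the $z_n$ are bounded, \eqref{selfimp} implies that $z_n\le Ce^{-c\Sigma_n}$. Hence
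\[
\sum_nz_n^{1+s}\le C^s\sum_n(\Sigma_n-\Sigma_{n-1})e^{-cs\Sigma_n}\le C^s\int_0^\oo e^{-cst}\,dt<\oo.\qedhere
\]
\end{proof}

We next bound the bubble in terms of the $z_n$. Let $s=1$ in cases (C) and (T), and $s=\frac12$ in case (G), so that $d_{\mathrm c}=2+2s$.

\begin{lemma}\label{bubble}
For $\lam<\lc$ and integers $r\ge1$,
\begin{equation}\label{equaltime}
G(u,0)\le Cr^{-d}X_r^s,\qquad|u|\ge d^2r.
\end{equation}
Furthermore,
\begin{equation}\label{bubblebound}
B\le C+C\sum_{n\ge0}2^{-n(d-d_{\mathrm c})}z_n^{1+s}.
\end{equation}
\end{lemma}

\begin{proof}
Let $D$ be a cube of $r^d$ vertices, and let $U(t)=\sum_{v,v'\in D}G(v-v',t)$. By Lemma \ref{basic}(b), and since $w_r(v-v')\ge e^{-d}$,
\[
r^{2d}G(u,0)\le U(0),\qquad\int_\TT U(t)\,dt\le e^dr^dX_r.
\]
In cases (C) and (T), we have $\int U\,dt\ge cU(0)$ by \eqref{harnack}, and \eqref{equaltime} follows.

In case (G), let $A=\sum_{v\in D}e^{i\theta_v}$. For any finite $L$ containing $D$, an integration by parts gives
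\begin{equation}\label{fsum}
\bigl(A\Omega,(H_L-E_L)A\Omega\bigr)=\sum_v\int\Bigl|\frac{\pd A}{\pd\theta_v}\Bigr|^2\Omega^2\,d\theta=r^d.
\end{equation}
By \eqref{FK} and the inequality $e^{-t}\ge1-t$, we find in the limit $L\uparrow\ZZ^d$ that $U(t)\ge U(0)-r^d|t|$. Since $U\ge0$, it follows that $\int U\,dt\ge U(0)^2/r^d$, and \eqref{equaltime} holds in this case also.

By Lemma \ref{basic}(b), $B\le C\sum_uG(u,0)\Ga(u)$. The terms with $|u|<d^2$ contribute at most $CX_1\le C$. On the shell $d^22^n\le|u|<d^22^{n+1}$, we use \eqref{equaltime} with $r=2^n$, and note that the sum of $\Ga$ over the shell is at most $CX_{2^n}$. The contribution of the shell is therefore at most
\[
C2^{-nd}X_{2^n}^{1+s}=C2^{-n(d-d_{\mathrm c})}z_n^{1+s}.\qedhere
\]
\end{proof}

\begin{theorem}\label{finitechi}
If $d\ge d_{\mathrm c}$, then $\chi(\lam)<\oo$ for all $\lam<\lc$. If $d>d_{\mathrm c}$, then moreover $\chi(\lam)\le C/(\lc-\lam)$ for $\frac12\lc\le\lam<\lc$.
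\end{theorem}

\begin{proof}
Let $\lam<\lam_1<\lc$. By Theorem \ref{improved} and \eqref{bubblebound}, $B(\lam_1)<\oo$, and Theorem \ref{pdi2} shows that $\chi(\lam)<\oo$. If $d>d_{\mathrm c}$, then Lemma \ref{IR} and \eqref{bubblebound} bound $B$ uniformly below $\lc$, and we may apply Theorem \ref{pdi2} with $\lam_1=\lc$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Only part (i) remains. Since $\chi(\lam)<\oo$, we may choose $n$ such that $C\int_{A_n}G\,dz\le\frac12$, where $C$ is the constant of Lemma \ref{tree}(a). That lemma then gives
\[
\sup_{\|x\|\ge k+n+3}G(x)\le\tfrac12\sup_{\|x\|\ge k}G(x),\qquad k\ge1,
\]
and exponential decay follows by iteration.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
Let $\lam<\lc$, let $L=(V,E)$ be a finite subgraph of $\ZZ^d$, and let $a\in\ZZ^V$. Let $\psi_a$ be the projection of $e^{ia\cdot\theta}\Omega$ onto $\Omega^\perp$. We apply Lemma \ref{split} to the vector $a$ placed at time $0$ and the vector $-a$ placed at time $t$. The two-point function of $L$ is at most $G$, so that, by \eqref{FK} and Theorem \ref{main}(i),
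\[
\bigl(\psi_a,e^{-t(H_L-E_L)}\psi_a\bigr)\le K_ae^{-\alpha t},\qquad t>0,
\]
where $\alpha$ depends on neither $L$ nor $a$. The spectral measure of $H_L-E_L$ in the vector $\psi_a$ is thus supported on $[\alpha,\oo)$. Since $\Omega$ is continuous and strictly positive, the $\psi_a$ span a dense subspace of $\Omega^\perp$. Hence the gap is at least $\alpha$.

Let $\lam>\lc$, and let $D$ and $A$ be as in \eqref{fsum}. By rotation invariance, $A\Omega$ is orthogonal to $\Omega$. As $L\uparrow\ZZ^d$, we have $\|A\Omega\|^2\to U(0)\ge M^2r^{2d}$. By \eqref{fsum} and the variational principle, the upper limit of the gap is at most $M^{-2}r^{-d}$, and $r$ is arbitrary.
\end{proof}

\begin{remark}
The critical point may equally be defined through the spontaneous magnetization. An external field $\gamma\ge0$ is represented by a ghost vertex $g$, coupled to each vertex of the discretized model with strength $\gamma\eps$ (or $\gamma$, in case (C)). The magnetization is then $G(0,g)$, which equals the quantity $h(g)$ of \eqref{entrance} with $S=\{g\}$ and $x=0$. By \eqref{mono}, the weight $\Psi$ of a walk avoiding $g$ is non-increasing in $\gamma$. The magnetization is therefore at most $\frac12\gamma\chi(\lam)$, and by Theorem \ref{finitechi} it vanishes as $\gamma\downarrow0$ when $\lam<\lc$. For $\lam>\lc$, it is standard that long-range order implies a positive spontaneous magnetization \cite{DLS}.
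\end{remark}

\section{In three dimensions}\label{sec-3d}

We have not proved sharpness for $d=3$ in cases (C) and (T), nor for $d=2$ in case (G). In the first two of these, the arguments above restrict the form that an intermediate phase could take.

\begin{theorem}\label{threed}
Let $d=3$, in case (C) or (T), and let $\lam<\lc$. Then $|u|\,G(u,0)\to0$ as $|u|\to\oo$. If $\chi(\lam)=\oo$, then $B(\lam')=\oo$ for every $\lam'>\lam$.
\end{theorem}

\begin{proof}
By Theorem \ref{improved}, $z_n\to0$, and the first claim follows from \eqref{equaltime}. The second is a restatement of Theorem \ref{pdi2}.
\end{proof}

What remains is to exclude an interval of values of $\lam$ on which $G$ decays faster than $|u|^{-1}$, but too slowly to be square-integrable. One place at which the present argument loses information is the bound $\el\ph_0\ph_x\bph_y\bph_{y'}\er\le P+Q$ in the proof of Lemma \ref{wronsk}. For neighbouring $y$ and $y'$, this ignores the mutual repulsion of two walks that end next to one another. In three dimensions, that repulsion is expected to reduce the left side by a power of the distance.

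\end{document}
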